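\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb,enumerate}

\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\hAut}{hAut}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IS}{\mathbb{S}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\bfE}{\mathbf{E}}
\newcommand{\bfK}{\mathbf{K}}
\newcommand{\bfW}{\mathbf{W}}
\newcommand{\bfY}{\mathbf{Y}}
\newcommand{\calb}{\mathcal{B}}
\newcommand{\calc}{\mathcal{C}}
\newcommand{\calq}{\mathcal{Q}}
\newcommand{\calu}{\mathcal{U}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
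\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\makeatletter\let\c@equation=\c@theorem\makeatother
\renewcommand{\theequation}{\thesection.\arabic{equation}}

\title[Aspherical manifolds which do not fiber]{Nil-terms, involutions and aspherical manifolds which do not fiber}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the existence part of the Borel Conjecture fails for fiber bundles. For every odd $n\ge 7$ we construct a map $E^{n+7}\to B^7$ of closed aspherical manifolds which is a block bundle with a closed aspherical fiber $F$, but is not homotopic to the projection of a topological fiber bundle. In particular $B\Homeo(F)\to B\hAut(F)$ has no section, and Nielsen realization for $\IZ/2$ fails even up to coherent homotopy. The obstruction lies in the Nil-terms of the algebraic $K$-theory of the sphere spectrum. It comes from Tate classes of the involution, which appear when an infinite cyclic subgroup is not orientable.
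\end{abstract}

\maketitle

\section*{Introduction}

\subsection{Motivation}

Let $F$ be a closed aspherical manifold. The \emph{Borel Conjecture} says that every homotopy equivalence from a closed manifold to $F$ is homotopic to a homeomorphism. In families one has to compare the spaces
\[
B\Homeo(F)\to B\widetilde{\Homeo}(F)\to B\hAut(F),
\]
which classify fiber bundles, block bundles and fibrations with fiber $F$. The second map is a weak equivalence if $\dim(F)\ge5$ and $\pi_1(F)$ satisfies the Farrell-Jones Conjecture, see~\cite{HLLRW}. The first map fails to be one already for high-dimensional tori~\cite{Hatcher}. So bundle structures are not unique, and what remains of rigidity is an existence problem.

\begin{question}[Fibering problem for aspherical manifolds]\label{que:fibering}
Is every fibration with fiber $F$ fiber homotopy equivalent to a fiber bundle? In particular, is every map of closed aspherical manifolds with homotopy fiber $F$ homotopic to the projection of a fiber bundle?
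\end{question}

The answer is yes over the circle if the Borel Conjecture holds for $F$ and for the total space, compare Farrell's fibering theorem~\cite{Farrell}. The first question has a positive answer over every base if $F$ is a torus or a hyperbolic manifold of dimension at least $3$, since then $\hAut(F)$ is equivalent to a group of affine maps or of isometries.

In a stable range the difference between bundles and block bundles is measured by the Whitehead spectrum of $F$ with its involution~\cite{WW3}. According to the Farrell-Jones Conjecture this spectrum is built from Nil-terms. L\"uck and Steimle~\cite{LS} prove, for coefficients in additive categories, that the Nil-terms split off. They also prove that the involution on them is induced, and so has no Tate cohomology, if the infinite virtually cyclic subgroups of type~I are \emph{orientable}. This condition excludes the fundamental group of the Klein bottle. Farrell, L\"uck and Steimle~\cite{FLS} use the vanishing of Tate cohomology to deform maps into approximate fibrations.

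We show that over the sphere spectrum Tate classes do occur when orientability fails, and that they give a negative answer to Question~\ref{que:fibering}.

\subsection{Aspherical manifolds which do not fiber}

Manifolds are topological unless stated otherwise. A \emph{fiber bundle} is a locally trivial bundle whose fibers are closed manifolds. The main result is

\begin{theorem}[Failure of fibering]\label{the:main}
Let $n\ge7$ be odd.

Then there are closed aspherical manifolds $F$, $B$ and $E$ of dimensions $n$, $7$ and $n+7$ and a map $p\colon E\to B$ such that:
\begin{enumerate}[(i)]
\item The map $p$ is the projection of a block bundle with fiber $F$. In particular its homotopy fiber is $F$, and $\pi_1(E)$ is an extension of $\pi_1(B)$ by $\pi_1(F)$;
\item The map $p$ is not homotopic to the projection of a fiber bundle. More generally, the associated fibration is not fiber homotopy equivalent to any fiber bundle.
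\end{enumerate}
\end{theorem}

Products with tori give examples over bases of every dimension $\ge7$. The base $B$ is the same for all $n$, so the failure persists when the dimension of the fiber is large compared with that of the base. The proof is completed in Section~\ref{sec:proofs}.

\subsection{Homotopy coherent Nielsen realization}

The monodromy of $p$ factors through a group of order two, and the same proof gives

\begin{theorem}[Failure of coherent Nielsen realization]\label{the:Nielsen}
For the manifolds $F$ of Theorem~\ref{the:main} there is a map $B\IZ/2\to B\widetilde{\Homeo}(F)$ such that the composite
\[
\RP^7\subset B\IZ/2\to B\widetilde{\Homeo}(F)\to B\hAut(F)
\]
does not lift to $B\Homeo(F)$. In particular, neither $B\Homeo(F)\to B\hAut(F)$ nor $B\Homeo(F)\to B\widetilde{\Homeo}(F)$ has a section up to homotopy.
\end{theorem}

\subsection{Involutions and non-vanishing of Tate cohomology}

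The topological Whitehead spectrum of the circle is the sum of two Nil-terms, and duality interchanges them~\cite{HKVWW}. Let $\bfW$ be this spectrum, with the involution obtained by composing duality with the reflection of the circle. This involution preserves each Nil-term. The precise twist, and the orientation character $w$ of the infinite dihedral group $D$, are fixed in Section~\ref{sec:circle}.

\begin{theorem}[The Tate spectrum of the Nil-terms]\label{the:Tate}
Let $n\ge 7$ be odd. Then the image of the homomorphism
\[
\Theta\colon L_n(\IZ D,w)\to\pi_0(\bfW^{hC_2})\cong\pi_0(\bfW^{tC_2}),
\]
which sends a quadratic Poincar\'e object to its self-dual Euler characteristic, is not finitely generated.
\end{theorem}

This is proved in Section~\ref{sec:element}. Note that the Nil-terms of the ring $\IZ$ vanish, so the phenomenon cannot be seen with integer coefficients.

\subsection{Earlier work and method}

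Block and Weinberger~\cite{BW} use Cappell's UNil-groups~\cite{Cappell} to construct homotopy involutions of aspherical manifolds which are not realized by group actions. We take from them the idea of gluing along a boundary which carries an exotic involution. A non-realizable action may still be realized by a bundle over $B\IZ/2$, since the Borel construction forgets the quotient space on which the UNil-obstruction lives. The new point here is an invariant which survives the Borel construction.

Positive results on Nielsen realization are due to Kremer~\cite{Kremer}, who also suggests studying the relation to coherent actions. In the smooth category there are other obstructions, see~\cite{FJ} for hyperbolic manifolds and~\cite{LinSha} for coherent actions on $4$-manifolds. We know of no earlier counterexample to Question~\ref{que:fibering} with high-dimensional fiber.

The index theorem of Weiss and Williams~\cite{WW3} says that the self-dual Euler characteristic of a fiber bundle vanishes in the Whitehead spectrum. We construct a homotopy involution for which this characteristic is governed by one explicit unitary $(2\times2)$-matrix over $\IZ D$. The matrix is modelled on the elements of $\operatorname{UNil}_3$ in~\cite{CD}, but no calculation of UNil is used. A trace then shows that a bundle structure would extend the Hopf map $\eta\colon S^5\to S^4$ stably over $\RP^{12}/\RP^4$. Adams' method~\cite{Adams} rules this out.


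\section{Spectra with involution and a stunted projective space}
\label{sec:stunted}

A $C_2$-spectrum is always a Borel one, i.e., a functor from $BC_2$ to spectra. We write $[A,\bfE]=\pi_0(F(A,\bfE)^{hC_2})$. Let $\sigma$ be the sign representation and $S(k\sigma)$ the unit sphere in $k\sigma$. Then $[S(k\sigma)_+,\bfE]$ is the group of sections over $\RP^{k-1}$ of the parametrized spectrum defined by $\bfE$. The cofiber sequence
\[
S(\sigma)_+\to S^0\xrightarrow{i}S^\sigma\xrightarrow{\delta}\Sigma S(\sigma)_+
\]
induces the exact sequence
\begin{equation}\label{eq:sequence}
\pi_1(\bfE)\xrightarrow{\delta^*}[S^\sigma,\bfE]\xrightarrow{i^*}[S^0,\bfE]\to\pi_0(\bfE).
\end{equation}
Put $\bfY=S^{5-5\sigma}\otimes\IS^\wedge_2$, and let $\eta\in\pi_1(\bfY)\cong\IZ/2$ be the generator. Put $\RP_k^l=\RP^l/\RP^{k-1}$.

\begin{lemma}\label{lem:Adams}
No map of spectra $\Sigma^{-4}\RP_5^{12}\to\IS^\wedge_2$ restricts to $\eta$ on the bottom cell.
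\end{lemma}
\begin{proof}
Let $\lambda$ be the canonical line bundle over $\RP^8$. The Thom spectrum of $4\lambda-4$ is $\Sigma^{-4}\RP_4^{12}$. It has a $KO$-Thom class $U$, since $4\lambda$ is spin. By the Thom isomorphism and~\cite{Adams},
\[
KO^0(\Sigma^{-4}\RP_5^{12})\cong\widetilde{KO}{}^0(\RP^8)\cdot U\cong\IZ/16,
\]
with generator $(\lambda-1)U$. An element restricts to the Hurewicz image of $\eta$ on the bottom cell if and only if it is a generator.

The cannibalistic class $\rho^3(4\lambda)$ is $(1+2\lambda)^2$, see~\cite{AdamsJ}. So the stable Adams operation satisfies $\psi^3(U)=9^{-1}(1+2\lambda)^2U$. We have $\psi^3(\lambda)=\lambda$ and $(1+2\lambda)^2(\lambda-1)=\lambda-1$. Hence $\psi^3$ acts on $\IZ/16$ by $9^{-1}$ and fixes no generator. But it fixes every class that comes from a map to the sphere.
\end{proof}

\begin{lemma}\label{lem:delta_eta}
The class $\delta^*\eta\in[S^\sigma,\bfY]$ has non-zero pullback to $S^\sigma\wedge S(7\sigma)_+$. In particular it has order two.
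\end{lemma}
\begin{proof}
There is a cofiber sequence
\[
S(\sigma)_+\to S(8\sigma)_+\to S^\sigma\wedge S(7\sigma)_+\to\Sigma S(\sigma)_+\to\Sigma S(8\sigma)_+.
\]
Its third map is the projection to $S^\sigma$ followed by $\delta$. This follows by naturality from the projection of pairs $(S(8\sigma),S(\sigma))\to(D(\sigma),S(\sigma))$.

If the pullback were zero, $\eta\colon\Sigma S(\sigma)_+\to\bfY$ would therefore extend over $\Sigma S(8\sigma)_+$. An extension is a map
\[
\Sigma^{-4}\bigl(S^{5\sigma}\wedge S(8\sigma)_+\bigr)_{hC_2}=\Sigma^{-4}\RP_5^{12}\to\IS^\wedge_2
\]
which is $\eta$ on the bottom cell. This contradicts Lemma~\ref{lem:Adams}.
\end{proof}

\begin{lemma}\label{lem:detection}
Let $\bfE$ be a $C_2$-spectrum with $\pi_1(\bfE)=0$. Consider a $C_2$-map $\Phi\colon\bfE\to\bfY$ and a class $\nu\in[S^\sigma,\bfE]$ with $\Phi\nu=\delta^*\eta$. Then the restriction of $i^*\nu\in[S^0,\bfE]$ to $\RP^7$ is not zero.
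\end{lemma}
\begin{proof}
Suppose that it is zero. Apply~\eqref{eq:sequence} to $F(S(8\sigma)_+,\bfE)$. We find that the pullback of $\nu$ to $S^\sigma\wedge S(8\sigma)_+$ is $\delta^*v$ for some non-equivariant class $v\in\pi_1F(S^7_+,\bfE)$. The inclusion $S^6\to S^7$ is nullhomotopic and $\pi_1(\bfE)=0$, so $v$ restricts to zero on $S^6$. Hence $\nu$ pulls back to zero on $S^\sigma\wedge S(7\sigma)_+$. Then so does $\Phi\nu$, contradicting Lemma~\ref{lem:delta_eta}.
\end{proof}


\section{Some categories with duality attached to spaces}
\label{sec:categories}

This section collects the results from hermitian $K$-theory and surgery which we need.

\subsection{Hermitian $K$-theory}

Let $(\calc,\calq)$ be a Poincar\'e category in the sense of~\cite{CDH1}. Its connective $K$-theory spectrum $\bfK(\calc,\calq)$ has a $C_2$-action, which depends only on the duality. There are natural maps
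\[
\operatorname{Pn}(\calc,\calq)\to\Omega^\infty\GW(\calc,\calq)\to\Omega^\infty\bfK(\calc,\calq)^{hC_2}
\]
from the space of Poincar\'e objects, which are additive for orthogonal sums. The following is proved in~\cite[Sections~3 and~4]{CDH2}.

\begin{enumerate}[(H1)]
\item The sequence $K_0(\calc)\to\GW_0(\calc,\calq)\to L_0(\calc,\calq)\to0$ is exact. Its first map is the hyperbolic map, which induces the transfer on $\bfK(\calc,\calq)$.

\item There is a natural equivalence $\bfK(\calc,\Sigma^{-1}\calq)\simeq S^{\sigma-1}\otimes\bfK(\calc,\calq)$. The Bott-Genauer sequence
\[
K_1(\calc)\to\GW_1(\calc,\calq)\xrightarrow{\partial}\GW_0(\calc,\Sigma^{-1}\calq)\to K_0(\calc)
\]
maps naturally, up to signs, to the sequence~\eqref{eq:sequence} for $\bfK(\calc,\Sigma^{-1}\calq)$. In particular an automorphism $\varphi$ of a Poincar\'e object $H$ of $(\calc,\calq)$ has a class $[\varphi]\in[S^\sigma,\bfK(\calc,\Sigma^{-1}\calq)]$.

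\item (Additivity) If $\varphi$ preserves a Lagrangian $\Lambda\to H$, then $[\varphi]$ is, up to sign, the image under $\delta^*$ of the $K_1$-class of the induced automorphism of $\Lambda$, or equally of $H/\Lambda$.
\end{enumerate}

\begin{lemma}\label{lem:corner}
Let $H$ be a Poincar\'e object with Lagrangians $\Lambda$ and $\Lambda'$ which are complementary, i.e., $\Lambda\oplus\Lambda'\to H$ is an equivalence. Let $\varphi$ be an automorphism of $H$ whose component $\varphi_{11}\colon\Lambda\to\Lambda$ is an equivalence. Then $[\varphi]=\pm\delta^*[\varphi_{11}]$.
\end{lemma}
\begin{proof}
A pair of complementary Lagrangians identifies $H$ with the hyperbolic object on the first one, compatibly with both. By assumption the Lagrangian $\varphi(\Lambda)$ is complementary to $\Lambda'$. Compare the identifications given by $(\Lambda,\Lambda')$ and by $(\varphi(\Lambda),\Lambda')$. We obtain an automorphism $\psi$ of $H$ which agrees with $\varphi$ on the Lagrangian $\Lambda$ and preserves the Lagrangian $\Lambda'$. It induces $\varphi_{11}$ on $H/\Lambda'\simeq\Lambda$. Now (H3) gives $[\psi^{-1}\varphi]=0$ and $[\psi]=\pm\delta^*[\varphi_{11}]$.
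\end{proof}

\subsection{Parametrized spectra and the index theorem}

Let $Z$ be a space and $\xi$ a stable spherical fibration over it. Let $\calc(Z)$ be the category of finite parametrized spectra over $Z$. For $Z=B\pi$ these are the finite $\IS[\pi]$-modules. Put
\[
\calb_\xi(P,P')=\colim_Z\,(S^{-\xi}\otimes P\otimes P').
\]
Then $\calq^s_\xi(P)=\calb_\xi(P,P)^{hC_2}$ and $\calq^q_\xi(P)=\calb_\xi(P,P)_{hC_2}$ are Poincar\'e structures on the opposite of $\calc(Z)$, compare~\cite[Section~4.4]{CDH1}. So, as usual in surgery, our forms are copairings on chains.

We write $\bfK(Z,\xi)$ for the resulting $K$-theory spectrum with $C_2$-action, and $\GW_*(Z,\xi)$ and $L_*(Z,\xi)$ for the groups of the quadratic structure. All of these are covariant in $(Z,\xi)$. If $Z$ is connected and $\xi$ has dimension $n$ and orientation character $w$, then the algebraic $\pi$-$\pi$-theorem identifies $L_0(Z,\xi)$ with Wall's group $L^h_n(\IZ[\pi_1Z],w)$, see~\cite[Section~1.2]{CDH3}.

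The \emph{Whitehead spectrum} $\Wh(Z,\xi)$ is the cofiber of the $C_2$-equivariant assembly map
\[
\colim_{z\in Z}\bfK(\{z\},\xi_z)\to\bfK(Z,\xi).
\]

Let $X$ be a finite Poincar\'e complex with Spivak fibration $-\xi$. The fundamental class and the diagonal make the constant spectrum $\IS_X$ a Poincar\'e object for $\calq^s_\xi$. Its class in $\Omega^\infty\bfK(X,\xi)^{hC_2}$ is the \emph{self-dual Euler characteristic}. For a fibration with such fibers $X_b$ we obtain a section $\chi$ of the fibration with fibers $\Omega^\infty\bfK(X_b,\xi_b)^{hC_2}$. It is invariant under fiber homotopy equivalence.

\begin{theorem}[Index theorem of Weiss and Williams]\label{the:index}
For a bundle of closed topological manifolds over a finite complex, the section $\chi$ lifts up to homotopy through the map on $C_2$-homotopy fixed points induced by the fiberwise assembly map.
\end{theorem}

This is the $K$-theoretic component of the excisive signature of~\cite[Chapters~1, 9 and~10]{WW3}. The comparison with the language used here is in~\cite[Section~4.6]{CDH2}. We apply the theorem only after pushing forward to the circle. There the finite, the finitely dominated and the non-connective versions of $K$-theory agree.

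\subsection{Surgery kernels}\label{subsec:kernels}

For a space $X$ over $Z$ let $P_X\in\calc(Z)$ be the push-forward of $\IS_X$. Let $f\colon M\to X$ be a map of Poincar\'e complexes over $(Z,\xi)$ which preserves the stable fundamental classes. Duality gives an Umkehr map $f^!\colon P_X\to P_M$ and an orthogonal decomposition
\[
P_M\simeq P_X\perp\Ker(f).
\]
Here $\Ker(f)$ is the cofiber of $f^!$, with the form pushed forward from $P_M$. For a map of Poincar\'e pairs which is an equivalence on the boundary, the Poincar\'e object $\Ker(f)$ is defined in the same way from relative chains.

The kernel has a quadratic refinement. Namely, evaluate the geometric Hopf invariant of $f^!$ on the fundamental class. This is a stable construction with values in $\calq^q_\xi(P_M)$, and its norm is the difference between the form of $M$ and the image of the form of $X$. Now project to the cofiber. For a degree one normal map and $Z=B\pi_1(X)$, the class of this refinement in $L_0(Z,\xi)$ is Wall's surgery obstruction. See~\cite{Ranicki80} and~\cite{CR}.


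\section{The Whitehead spectrum of the circle}
\label{sec:circle}

\begin{notation}
Fix an odd integer $n=2r+5\ge7$. Let $G=\{1,\tau\}$ be a group of order two. It will act on spaces, whereas $C_2$ acts by duality. Consider the $G$-representations
\[
T=\IR^r\oplus\sigma^{r+5},\qquad T'=\IR^{r-1}\oplus\sigma^{r+5},
\]
of dimensions $n$ and $n-1$. Let $G$ act on $S^1\subset\mathbb{C}$ by conjugation. Then $S^1_{hG}=BD$ for the infinite dihedral group $D=\langle a,b\mid a^2,b^2\rangle$, and $t=ba$ generates $\pi_1(S^1)$.

We regard $T$ and $T'$ also as vector bundles over $BD$. Their orientation character is given by $w(a)=w(b)=(-1)^{r+1}$. For odd $d\ge1$ let $\iota_d\colon D\to D$ be induced by the $G$-map $z\mapsto z^d$.
\end{notation}

\subsection{The obstruction}

The group $G\times C_2$ acts on $\bfK(S^1,T)$ and on $\Wh(S^1,T)$. Restrict these actions to the diagonal subgroup, which we identify with both $G$ and $C_2$. Denote the resulting $C_2$-spectra by $\bfK$ and $\bfW$.

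\begin{definition}[Framed $G$-spaces and their obstruction]\label{def:framed}
A \emph{framed $G$-space} consists of
\begin{enumerate}[(i)]
\item a $G$-space $X$ whose underlying space is a finite oriented Poincar\'e complex of dimension $n$;
\item a map $c\colon S^T\to\Sigma^\infty X_+$ of Borel $G$-spectra whose underlying map represents the fundamental class;
\item a $G$-map $\rho\colon X\to S^1$.
\end{enumerate}
The map $c$ identifies the vertical Spivak fibration of $X_{hG}\to BG$ with $-T$. So $P_X\in\calc(S^1)$ is a $G$-equivariant Poincar\'e object and defines a class in $\pi_0\bfK(S^1,T)^{h(G\times C_2)}$. Let $o(X)\in[S^0,\bfW]$ be its image.
\end{definition}

We regard $o(X)$ as a section of a parametrized spectrum over $BG$.

\begin{lemma}\label{lem:obstruction}
Let $u\colon B\to BG$ be a map from a finite complex. If the pullback of $X_{hG}\to BG$ along $u$ is fiber homotopy equivalent to a fiber bundle, then $u^*o(X)=0$.
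\end{lemma}
\begin{proof}
Push the lift of Theorem~\ref{the:index} forward along $\rho$. Since assembly is natural, the class of $P_X$ in $\Wh(S^1,T)$ becomes zero as a section over $B\times BC_2$. Restrict to the graph of $u$.
\end{proof}

\begin{lemma}\label{lem:connected}
We have $\pi_k(\bfW)=0$ for $k\le1$. Hence the maps $i^*\colon[S^\sigma,\bfW]\to[S^0,\bfW]$ and $\pi_0(\bfW^{hC_2})\to\pi_0(\bfW^{tC_2})$ are bijective.
\end{lemma}
\begin{proof}
In degrees $\le1$ the $K$-groups of $\IS$ and $\IS[t^{\pm1}]$ are those of $\IZ$ and $\IZ[t^{\pm1}]$. So the assembly map is bijective in these degrees by the Bass-Heller-Swan Theorem. The other claims follow from~\eqref{eq:sequence} and from the norm sequence.
\end{proof}

\subsection{The diagonal involution}

Let $R=\IS[t^{\pm1}]$ be the spherical group ring of $\IZ$, an $E_\infty$-ring, and let $\widehat R$ be its $2$-completion. For a connective $E_\infty$-ring $A$ let $\bfK(A,T)$ be the $K$-theory of finite $A$-modules with the duality given by $S^{-T}\otimes P\otimes_AP'$. Here $C_2$ flips the factors and acts on $T$ as $G$ does.

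\begin{lemma}\label{lem:diagonal}
The category $\calc(S^1)$ with the diagonal duality is the category of finite $R$-modules with the duality just described. In particular $\bfK\simeq\bfK(R,T)$. The map $z\mapsto z^d$ corresponds to the ring map $t\mapsto t^d$.
\end{lemma}
\begin{proof}
We have $\calb_T(P,P')=S^{-T}\otimes(P\otimes P'\otimes\IS[\IZ])_{h(\IZ\times\IZ)}$, where $(j,j')$ acts on the set $\IZ$ by $k\mapsto k+j-j'$. The generator of $C_2$ flips the factors and sends $k$ to $-k$. The element $\tau$ acts on $T$, and by $-1$ on all three copies of $\IZ$.

The diagonal duality belongs to the bilinear functor $\calb_T(P,\tau^*P')$. In it $(j,j')$ acts by $k\mapsto k+j+j'$. The generator of the diagonal subgroup flips the factors, acts on $T$ and fixes $k$. This is $S^{-T}\otimes P\otimes_RP'$ with the stated symmetry. The identification is one of discrete sets with group action, so it is coherent, and it is natural for multiplication by $d$.
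\end{proof}

Restriction along the double covering $S^1\to BD$, together with the transfer on forms, is a duality preserving functor $\calc(BD)\to\calc(S^1)^{hG}$. For a Poincar\'e complex over $BD$ it yields the equivariant Poincar\'e object of the double covering, and likewise for kernels. Passing to the diagonal, we obtain a duality preserving functor
\[
\res\colon\calc(BD)\to\{\text{finite $R$-modules}\},
\]
for the twist $T$ as well as for $T'$. It induces a homomorphism $\GW_0(BD,T)\to[S^0,\bfW]$. Hyperbolic classes map to transfers from $\pi_0(\bfW)=0$. So by (H1) we obtain
\begin{equation}\label{eq:Theta}
\Theta\colon L_n(\IZ D,w)=L_0(BD,T)\to[S^0,\bfW].
\end{equation}
The decorations $h$ and $s$ agree here, since the Whitehead group of $D$ vanishes.

\subsection{Traces}

Let $A$ be a connective $E_\infty$-ring. The Dennis trace is a natural $C_2$-map from $\bfK(A,0)$ to $\operatorname{THH}(A)$ with its dihedral involution, see~\cite{DO} and~\cite{DMPR}. Multiplying the factors of the cyclic bar construction gives a $C_2$-map from $\operatorname{THH}(A)$ to $A$ with the trivial action. The composite sends a finite module to its dimension, i.e., to the trace of its identity.

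We need a twisted version. Desuspending a module $k$ times desuspends its tensor square by $S^{k+k\sigma}$. Taking $k=r+5$, we see that the duality for $T$ is equivalent to the one for the trivial virtual representation of dimension $-5$. Hence (H2) gives $\bfK(A,T)\simeq S^{5-5\sigma}\otimes\bfK(A,0)$. We obtain a $C_2$-map
\[
\dim\colon\bfK(A,T)\to S^{5-5\sigma}\otimes A
\]
which is natural in $A$. On homotopy groups it is the untwisted map up to sign.

\begin{lemma}\label{lem:dimension}
For $d\in\IZ$ the map $\dim\colon K_1(\widehat R)\to\pi_1(\widehat R)$ sends the class of the unit $1+2t^d$ to $\eta t^{2d}$.
\end{lemma}
\begin{proof}
The dimension of an invertible module is the symmetry automorphism of its tensor square. Hence the dimension of the loop given by a unit $v$ is $v^{-2}$ times the $\pi_1$-component of the restriction to $\RP^1$ of the total square $P(v)\in\widehat R^0(BC_2)$.

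We have $P(v+v')=P(v)+P(v')+\tr(vv')$, and $P(t^d)=t^{2d}$ because $t$ comes from a commutative group. The restriction of $\tr(1)$ to $\RP^1$ is $2+\eta$. For $v=1+t^d+t^d$ we get
\[
P(v)|_{\RP^1}=1+2t^{2d}+(2+\eta)(2t^d+t^{2d})=v^2+\eta t^{2d}.
\]
Finally $\eta v^{-2}=\eta$, since $2\eta=0$.
\end{proof}

\begin{lemma}\label{lem:Phi}
For every odd $e\ge1$ there is a $C_2$-map $\Phi_e\colon\bfW\to\bfY$ whose composite with $\bfK\to\bfW$ is homotopic to
\[
\bfK(R,T)\to\bfK(\widehat R,T)\xrightarrow{\dim}S^{5-5\sigma}\otimes\widehat R\to\bfY,
\]
where the last map takes the coefficient of $t^{2e}$.
\end{lemma}
\begin{proof}
We must show that the displayed map becomes nullhomotopic on the source $\bfK^{\%}$ of the assembly map. Choose an odd prime $\ell$ which does not divide $e$. The $G$-map $z\mapsto z^\ell$ induces compatible self-maps of $\bfK^{\%}$ and of $\bfK$.

The coefficient of $t^{2e}$ vanishes on the image of the ring map $t\mapsto t^\ell$. By naturality of $\dim$, the map $\bfK^{\%}\to\bfY$ therefore becomes nullhomotopic after composition with the self-map of $\bfK^{\%}$. The underlying spectrum of $\bfK^{\%}$ is $S^1_+\otimes K(\IS)$, so this self-map is a $2$-adic equivalence. Since $\bfY$ is $2$-complete, it induces a bijection on $[\bfK^{\%},\bfY]$. The claim follows.
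\end{proof}


\section{An element in the $L$-theory of the infinite dihedral group}
\label{sec:element}

Put $m=(n-1)/2=r+2$ and $\epsilon=(-1)^m$. Equip $\IZ D$ with the involution $\overline g=w(g)g^{-1}$. Every element $g\in D$ of order two satisfies $\overline g=-\epsilon g$. Hence $2g=g-\epsilon\overline g$ lies in the subgroup
\[
I=\{y-\epsilon\overline y\mid y\in\IZ D\}.
\]
Consider the invertible matrix
\begin{equation}\label{eq:alpha}
\alpha=\begin{pmatrix}1&b\\0&1\end{pmatrix}\begin{pmatrix}1&0\\2a&1\end{pmatrix}\begin{pmatrix}1&-b\\0&1\end{pmatrix}=\begin{pmatrix}1+2ba&-2bab\\2a&1-2ab\end{pmatrix}.
\end{equation}

\begin{lemma}\label{lem:alpha}
The matrix $\alpha$ is an isometry of the hyperbolic $\epsilon$-quadratic form $(y_1,y_2)\mapsto\overline{y_1}y_2\in\IZ D/I$.
\end{lemma}
\begin{proof}
The three conditions for this are
\begin{align*}
\overline{\alpha_{11}}\alpha_{22}+\epsilon\,\overline{\alpha_{21}}\alpha_{12}&=(1+2ab)(1-2ab)+4abab=1;\\
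\overline{\alpha_{11}}\alpha_{21}&=2a+4aba\in I;\\
\overline{\alpha_{12}}\alpha_{22}&=2\epsilon\,bab-4\epsilon\,babab\in I.
\end{align*}
The last two hold because $a$, $aba$, $bab$ and $babab$ have order two.
\end{proof}

Let $H$ be the hyperbolic Poincar\'e object on $\Sigma^m\IS[D]$ for the structure $\calq^q_{T'}$. Homotopy classes of endomorphisms of its underlying module are $(2\times2)$-matrices over $\IZ D$. The group $\pi_0\calq^q_{T'}(H)$ is the group of $\epsilon$-quadratic forms of rank two over $\IZ D$. So by Lemma~\ref{lem:alpha} we can choose an automorphism $\widetilde\alpha$ of the Poincar\'e object $H$ which lifts $\alpha$. Since $\calq^q_T=\Sigma^{-1}\calq^q_{T'}$, we may define
\[
\beta=[\widetilde\alpha]\in\GW_1(BD,T'),\qquad x=[\partial\beta]\in L_0(BD,T)=L_n(\IZ D,w).
\]
For odd $d\ge1$ let $\nu_d\in[S^\sigma,\bfW]$ be the image of $\res(\iota_{d*}\beta)$. By (H2) we have
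\begin{equation}\label{eq:Theta_nu}
\Theta(\iota_{d*}x)=\pm i^*\nu_d.
\end{equation}

\begin{lemma}\label{lem:computation}
Let $d,e\ge1$ be odd. Then $\Phi_e\nu_d=\delta^*\eta$ if $d=e$, and $\Phi_e\nu_d=0$ otherwise.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:Phi} we may compute over $\widehat R$. Apply $\iota_{d*}$, then $\res$, and then extend scalars to $\widehat R$. These functors preserve dualities. So $H$ becomes a Poincar\'e object with two complementary Lagrangians, each a shift of a free module of rank two.

The entry $\alpha_{11}=1+2t$ becomes $1+2t^d$ under $\iota_d$. With respect to the $R$-basis $\{1,a\}$ of $\IS[D]$, it is the diagonal matrix with entries $1+2t^d$ and $1+2t^{-d}$. This is invertible over $\widehat R$. By Lemma~\ref{lem:corner} the class of the automorphism in $[S^\sigma,\bfK(\widehat R,T)]$ is
\[
\pm\delta^*\bigl([1+2t^d]+[1+2t^{-d}]\bigr).
\]
By Lemma~\ref{lem:dimension} its dimension is $\delta^*(\eta t^{2d}+\eta t^{-2d})$. Now take the coefficient of $t^{2e}$.
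\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:Tate}]
By Lemma~\ref{lem:connected} the homomorphisms $\Phi_e\circ(i^*)^{-1}$ are defined on $[S^0,\bfW]=\pi_0(\bfW^{hC_2})\cong\pi_0(\bfW^{tC_2})$. By~\eqref{eq:Theta_nu} and Lemmas~\ref{lem:delta_eta} and~\ref{lem:computation}, they map the subgroup generated by the elements $\Theta(\iota_{d*}x)$ onto an infinite direct sum of copies of $\IZ/2$.
\end{proof}


\section{Some spaces with involution associated to this element}
\label{sec:spaces}

\subsection{An exotic involution on the boundary of a solid torus}

Let $W$ be the product of $S^1$ and the unit disc in $\IR^r\oplus\sigma^{r+4}$, with the diagonal $G$-action. Its tangent bundle is equivariantly isomorphic to $W\times T$.

The fixed set of $\partial W$ has codimension $r+5$. Let $\widetilde N\subset\partial W$ be the complement of an invariant open tubular neighborhood of it, and put $N=\widetilde N/G$. This is a compact smooth manifold of dimension $n-1\ge6$. The projection to $S^1$ gives a map $N\to BD$ which is an isomorphism on fundamental groups.

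By Wall's realization theorem~\cite[Theorem~6.5]{Wall} there is a smooth degree one normal map
\[
f\colon V\to N\times[0,1]
\]
with surgery obstruction $x$. It is the identity over $N\times\{0\}\cup\partial N\times[0,1]$ and a homotopy equivalence over $N\times\{1\}$. Let $\widetilde f\colon\widetilde V\to\widetilde N\times[0,1]$ be its double covering.

Attach a collar $\partial W\times[0,1]$ to $W$, and replace $\widetilde N\times[0,1]$ by $\widetilde V$. We obtain a compact smooth $G$-manifold $J$ and a $G$-map $J\to W$. It restricts to a $G$-homotopy equivalence $h\colon\partial J\to\partial W$. The normal structure of $f$ extends the framing of $W$ to a stable equivariant isomorphism of the tangent bundle of $J$ with $J\times T$. The Pontrjagin-Thom construction gives an equivariant stable fundamental class
\[
c_J\colon S^T\to\Sigma^\infty(J/\partial J).
\]

Let $Y=W\cup_h(\partial J\times[0,1])$ be obtained by attaching the mapping cylinder of $h$. We identify its free end with $\partial J$. Then $(Y,\partial J)$ is a Poincar\'e pair with $Y\simeq S^1$. Using a collar of $J$, we obtain a $G$-map $J\to Y$ which is the identity on $\partial J$. Let $\phi\colon Y\to W\to S^1$ be the projection.

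\subsection{Reflection}

We apply the reflection trick of Davis~\cite[Section~11.1]{Davis}. Choose an equivariant smooth triangulation of $J$, see~\cite{Illman}, and pass to the barycentric subdivision of $\partial J$. This is a flag complex. Color the barycenter of a $(j-1)$-simplex by $j\in\{1,\ldots,n\}$, and let $\partial_j\subset\partial J$ be the union of the dual cells of the vertices of color $j$. It is a $G$-invariant disjoint union of discs.

Put $\Omega=\{\pm1\}^n$. For a space $Z$ containing $\partial J$ define
\[
\calu(Z)=(\Omega\times Z)/\!\sim,
\]
where $(\omega,z)\sim(\omega',z)$ if $z\in\partial_j$ for all $j$ with $\omega_j\ne\omega'_j$. We call the image of $\{\omega\}\times Z$ the \emph{chamber} $\omega$. If $Z$ is a compact manifold with boundary $\partial J$, then $\calu(Z)$ is a closed manifold. It is aspherical if $Z$ is, by Davis' theorem. Put
\[
M=\calu(J),\qquad X=\calu(Y).
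\]
The group $G$ acts on both, preserving every chamber, and there is a $G$-map $g\colon M\to X$. The space $M$ is a closed manifold.

\begin{lemma}\label{lem:block}
There is a closed aspherical $n$-manifold $F\simeq X$ with the following property. For every connected simplicial complex $B$ and every map $u\colon B\to BG$, the pullback of $X_{hG}\to BG$ is equivalent to a block bundle $E\to B$ with fiber $F$. If $B$ is a closed PL-manifold, then $E$ is a closed manifold.
\end{lemma}
\begin{proof}
We use the following fact. An oriented finite Poincar\'e pair of dimension $k\ge6$, whose boundary is a closed manifold and whose total space is homotopy equivalent to $S^1$, is homotopy equivalent relative boundary to a compact manifold. Indeed, its total surgery obstruction~\cite[Section~17]{Ranicki92} lies in the $k$-th structure group of $S^1$. This group is zero by Shaneson's calculation of $L_*(\IZ[\IZ])$, see~\cite{Shaneson}.

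Applied to $(Y,\partial J)$, this gives a compact manifold $Z\simeq Y$ with boundary $\partial J$. Put $F=\calu(Z)$.

Let $\widetilde B\to B$ be the double covering classified by $u$. Over a simplex $s$ the pair $(Y,\partial J)\times_G\widetilde B$ is $(Y,\partial J)\times s$. By induction over the skeleta we construct compact manifolds $Z_s$ and homotopy equivalences $Z_s\to Y\times s$. Over each vertex we take $Z$. In general we require that $\partial Z_s$ is the union of $\partial J\times s$ and the $Z_{s'}$ for the proper faces $s'$ of $s$, and that the map extends the given ones. This union is a closed manifold which is mapped by a homotopy equivalence to the boundary of $Y\times s$. So $Z_s$ exists by the fact above.

The Whitehead group of $\IZ$ vanishes. Hence repeated use of the $s$-Cobordism Theorem gives homeomorphisms $Z_s\cong Z\times s$ which respect faces and are standard on $\partial J\times s$. Thus the $Z_s$ form a block bundle whose boundary is the bundle $\partial J\times_G\widetilde B$. The subspaces $\partial_j$ are $G$-invariant, so we can apply $\calu$ blockwise. This gives a block bundle $E$ with fiber $F$ and a blockwise homotopy equivalence $E\to X\times_G\widetilde B$. Finally, the total space of a block bundle with closed manifold fibers over a closed PL-manifold is a closed manifold.
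\end{proof}

\subsection{Framings and a map to the circle}

\begin{lemma}\label{lem:framing}
There is an equivariant stable fundamental class $c_M\colon S^T\to\Sigma^\infty M_+$ whose composite with the collapse onto any chamber is $\pm c_J$.
\end{lemma}
\begin{proof}
Put $J_0=J$, and let $J_j$ be the double of $J_{j-1}$ along the face lying over $\partial_j$. Then $J_n=M$. We can identify $J_j$ with an invariant submanifold of codimension zero in $\partial(J_{j-1}\times[-1,1])$. It is the union of $J_{j-1}\times\{\pm1\}$ and the product of that face with $[-1,1]$.

The boundary map of the pair, followed by the collapse, is a $G$-map
\[
\Sigma(J_{j-1}/\partial J_{j-1})\to\Sigma(J_j/\partial J_j)
\]
of degree one. Its composite with the collapse onto either half is stably plus or minus the identity. Now start with $c_J$ and use induction on $j$.
\end{proof}

The map $g$ has degree one, so $c_X=g_*c_M$ is an equivariant stable fundamental class for $X$.

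The obvious map $X\to Y\to S^1$ would treat all chambers alike, and their contributions would cancel. We therefore single out one chamber.

\begin{lemma}\label{lem:reference}
There is a $G$-map $\rho\colon X\to S^1$ whose restriction to the chamber $\omega$ is $G$-homotopic to $\phi^{d(\omega)}$, where
\[
d(\omega)=1+2\cdot\#\{j\mid\omega_j=-1\}.
\]
\end{lemma}
\begin{proof}
The restriction of $\phi^2$ to $\partial_j$ is $G$-homotopic to the constant map $1$. Indeed, for two discs interchanged by $\tau$, choose a nullhomotopy on one and transport it to the other. An invariant disc contracts equivariantly to its center, where $\phi$ takes the value $\pm1$.

By equivariant homotopy extension there is a $G$-map $\phi_j\colon Y\to S^1$ which is $G$-homotopic to $\phi^2$ and equal to $1$ on $\partial_j$. Put
\[
\rho[\omega,y]=\phi(y)\cdot\prod_{j\,:\,\omega_j=-1}\phi_j(y).
\]
This is well-defined because $\phi_j=1$ on $\partial_j$.
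\end{proof}

Thus $(X,c_X,\rho)$ and $(M,c_M,\rho\circ g)$ are framed $G$-spaces in the sense of Definition~\ref{def:framed}.


\section{Computing the obstruction and proving the main results}
\label{sec:proofs}

\begin{lemma}\label{lem:sum}
For suitable signs we have in $[S^0,\bfW]$
\[
o(M)-o(X)=\sum_{\omega\in\Omega}\pm\Theta(\iota_{d(\omega)*}x).
\]
\end{lemma}
\begin{proof}
The decomposition $P_M\simeq P_X\perp\Ker(g)$ of Subsection~\ref{subsec:kernels} is natural, and hence $G$-equivariant. So the left side is the class of $\Ker(g)$.

Each chamber of $M$ contains a copy of $\widetilde V$, on which $g$ is $\widetilde f$. On the complement of the interiors of these copies, $g$ is a homotopy equivalence onto the corresponding subspace of $X$. Collapse these complements. The collapse maps are equivariant and commute with $g$, with the Umkehr maps and with the diagonals. So they identify $\Ker(g)$, as an equivariant Poincar\'e object, with the orthogonal sum of the kernels of the copies of $\widetilde f$.

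By Lemma~\ref{lem:framing}, the copy in the chamber $\omega$ carries the fundamental class given by the normal structure of $f$, up to sign. By Lemma~\ref{lem:reference}, its map to $S^1$ is $G$-homotopic to the standard one followed by $z\mapsto z^{d(\omega)}$. So its kernel is the restriction along $S^1\to BD$ of $\iota_{d(\omega)*}\Ker(f)$, possibly with the negative form. The object $\Ker(f)$ has a quadratic refinement whose class in $L_n(\IZ D,w)$ is $x$. The claim follows from the definition~\eqref{eq:Theta} of $\Theta$.
\end{proof}

\begin{lemma}\label{lem:nonzero}
The restriction of $o(X)$ to $\RP^7$ is not zero.
\end{lemma}
\begin{proof}
Since $G$ acts on the closed manifold $M$ by homeomorphisms, $M\times_GS^7\to\RP^7$ is a fiber bundle. So $o(M)$ restricts to zero by Lemma~\ref{lem:obstruction}. By Lemma~\ref{lem:sum} and~\eqref{eq:Theta_nu}, the restriction of $o(X)$ is therefore that of $i^*\nu$, where
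\[
\nu=\sum_{\omega\in\Omega}\pm\nu_{d(\omega)}\in[S^\sigma,\bfW].
\]
Exactly one chamber has $d(\omega)=1$. Hence $\Phi_1\nu=\delta^*\eta$ by Lemma~\ref{lem:computation}. Now apply Lemmas~\ref{lem:detection} and~\ref{lem:connected}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:Nielsen}]
Apply Lemma~\ref{lem:block} to a simplicial model of $BG$. We obtain a map $BG\to B\widetilde{\Homeo}(F)$ whose composite to $B\hAut(F)$ classifies $X_{hG}\to BG$. By Lemmas~\ref{lem:obstruction} and~\ref{lem:nonzero}, the restriction of this fibration to $\RP^7$ is not fiber homotopy equivalent to a fiber bundle. A section of either of the two maps in the theorem would provide such a bundle.
\end{proof}

It remains to make the base aspherical. The hyperbolization of Gromov and Davis-Januszkiewicz~\cite[Sections~1 and~4]{DJ} gives a closed aspherical PL-manifold $B$ and a map $u\colon B\to\RP^7$ of degree one which pulls back the stable tangent bundle of $\RP^7$ to that of $B$. Since $\RP^7$ is parallelizable, $B$ is stably parallelizable.

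\begin{lemma}\label{lem:injective}
For every parametrized spectrum $\mathcal{E}$ over $\RP^7$, pullback along $u$ is injective on homotopy classes of sections.
\end{lemma}
\begin{proof}
Sections of $u^*\mathcal{E}$ are maps $u_!\IS_B\to\mathcal{E}$, and pullback is composition with the counit $u_!\IS_B\to\IS_{\RP^7}$. So it suffices to split the counit.

By Atiyah duality for the framed manifold $\RP^7$, homotopy classes of maps $\IS_{\RP^7}\to u_!\IS_B$ correspond to elements of $\pi_7^s(B_+)$. Take a framed fundamental class of $B$. Since $u$ has degree one, the composite of the corresponding map with the counit has degree one on each fiber. Hence it is an equivalence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:main}]
Apply Lemma~\ref{lem:block} to $u\colon B\to\RP^7\subset BG$. We obtain a block bundle $p\colon E\to B$ with fiber $F$, where $E$ is a closed manifold of dimension $n+7$. Since $F$ and $B$ are aspherical, so is $E$. This proves~(i).

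The fibration associated to $p$ is the pullback of $X_{hG}\to BG$. We have $u^*o(X)\ne0$ by Lemmas~\ref{lem:nonzero} and~\ref{lem:injective}. By Lemma~\ref{lem:obstruction} this fibration is not fiber homotopy equivalent to a fiber bundle. Homotopic maps have equivalent associated fibrations, so~(ii) follows.
\end{proof}


\section{On the scope of the examples}

\begin{remark}[The involution is essential]
The space $X$ has the $G$-homotopy type of a finite simplicial $G$-complex. An equivariant regular neighborhood of this complex in a representation is a compact $G$-manifold with boundary. So the fibration associated to $p$ is fiber homotopy equivalent to a bundle of compact manifolds \emph{with boundary}. In particular the obstruction of Dwyer, Weiss and Williams~\cite{DWW}, which ignores duality, vanishes.
\end{remark}

\begin{remark}[Orientability]
A chamber of $X$ is an equivariant retract of $X$. Hence $\pi_1(E)$ contains the semi-direct product $\IZ\rtimes\pi_1(B)$, where $\pi_1(B)$ acts by $-1$ through its surjection onto $G$. Since $\pi_1(B)$ is torsionfree, $\pi_1(E)$ contains the fundamental group of the Klein bottle. So it violates the orientability condition of~\cite{LS}.
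\end{remark}

\begin{remark}[Open cases]
The dimension $7$ of the base comes from the order of $\widetilde{KO}{}^0(\RP^8)$ in Lemma~\ref{lem:Adams}. We do not claim that it is minimal. Our argument leaves Question~\ref{que:fibering} open for bases of dimension $2$ to $6$, for tori as bases, and for fibers of even dimension.
\end{remark}


\end{document}
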